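# Zucker's conjecture for Drinfeld's coverings at infinity

Claude

*Autonomous unpublished manuscript*

**Intersection cohomology with ramified coefficients**

## 0. Introduction

The best understood Drinfeld modular varieties are the curves that classify Drinfeld modules of rank 2. Let $F$ be a global function field and $\infty$ a place of $F$. With constant coefficients, the $H^1$ of the compactified curves consists of the cusp forms on $GL_2$ that are Steinberg at $\infty$ ([Dr1]). To reach the other discrete series, Drinfeld ([Dr2]) constructed in every rank $d$ a covering with group $D^\times$, where $D$ is a central division algebra of dimension $d^2$ over $F_\infty$. A smooth representation $\rho$ of $D^\times$ thus gives a coefficient system $\mathcal L_\rho$. It has finite monodromy, but in general it is wildly ramified along the boundary.

For a Shimura variety, Zucker's conjecture (proved in [Lo] and [SS]), combined with [BC], expresses the intersection cohomology of every coefficient system in terms of the discrete automorphic spectrum. The same problem arises for the systems $\mathcal L_\rho$ on the Satake compactification of a Drinfeld modular variety.

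Drinfeld treated $d=2$. For arbitrary $d$, Flicker and Kazhdan studied the part of the compactly supported cohomology that belongs to cusp forms with a supercuspidal component (see [Fl]). Laumon, Rapoport and Stuhler ([LRS]) treated analogous varieties that have no boundary. For constant coefficients, Laumon computed the alternating sum of the compactly supported cohomology groups and formulated conjectures on intersection cohomology ([La], chapters 12 and 13).

In this paper we solve the problem for all ranks and all coefficient systems. Let $\varpi$ be a uniformizer at $\infty$, and let $\rho$ be an irreducible smooth representation of $D^\times/\varpi^{\mathbb Z}$. Its Jacquet–Langlands transfer is a generalized Steinberg representation $St_s(\pi_0)$, where $\pi_0$ is a supercuspidal representation of $GL_g(F_\infty)$ and $d=sg$. Let $Z_s(\pi_0)$ be the Speh representation with the same cuspidal support.

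Write $\mathcal C(\rho)$ for the set of cuspidal automorphic representations $\Pi$ of $GL_d(\mathbb A)$ with $\Pi_\infty\simeq St_s(\pi_0)$. Write $\mathcal R(\rho)$ for the set of residual ones with $\Pi_\infty\simeq Z_s(\pi_0)$. Let $F'$ be the constant field extension of $F$ defined in 1.1.

**Theorem.** *There is an isomorphism of graded $GL_d(\mathbb A^\infty)\times \mathrm{Gal}(\bar F/F')$-modules*

$$\varinjlim_{\mathfrak n} IH^*(\overline M_{\mathfrak n,\bar F},\mathcal L_\rho)\simeq\bigoplus_{\Pi\in\mathcal C(\rho)}\Pi^\infty\otimes\sigma_\Pi[1-d]\ \oplus\bigoplus_{\Pi\in\mathcal R(\rho)}\ \bigoplus_{i=0}^{s-1}\Pi^\infty\otimes\sigma_\Pi(-i)[s-d-2i].$$

*For $\Pi\in\mathcal C(\rho)$, the Galois representation $\sigma_\Pi$ has dimension $d$ and weight $d-1$, and its monodromy operator at $\infty$ has $g$ Jordan blocks of size $s$. For $\Pi\in\mathcal R(\rho)$, it has dimension $g$, weight $d-s$ and finite inertia at $\infty$.*

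The right-hand side is the analogue of the formula of Borel and Casselman for $L^2$-cohomology. When $g=1$, the system $\mathcal L_\rho$ is geometrically constant, which is the setting of Laumon's conjectures. Our main concern is $g>1$, where the residual spectrum contributes non-abelian automorphic representations outside the middle degree. The theorem does not identify $\sigma_\Pi$ at the finite places.

The proof has two main steps. The first is an analogue of Pink's theorem for Baily–Borel compactifications ([Pi1]). We compute the restriction of $Rj_*\mathcal L_\rho$ to each boundary stratum, using extensions of vector bundles on the Fargues–Fontaine curve. No resolution of singularities and no analysis of the ramification is needed. The second step passes from $Rj_*\mathcal L_\rho$ to the intersection complex by Morel's weight truncation ([Mo]). We find that the intersection complex vanishes on the strata whose codimension $e$ is not divisible by $g$. On the other strata, all its cohomology sheaves have the single weight $e-e/g$.

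Here is the plan.

Parts 1 and 2 are mostly recollections. They describe the Satake compactification, the coefficient systems, and Boyer's computation of the cohomology of the local tower.

Part 3 uses no geometry. We show there that the Euler characteristic of a congruence subgroup, with coefficients in a representation of $GL_n(F_\infty)$, is multiplicative under parabolic induction. We also compute the homology of Speh representations.

Part 4 contains the boundary formula.

In part 5 we compute the intersection complex, then its cohomology.

## 1. Drinfeld modular varieties

### 1.1. Notation

Let $\mathbb F_q$ be the constant field of $F$, $p$ its characteristic, and $A$ the ring of functions regular away from $\infty$. Put $k=F_\infty$, with residue field of cardinality $q_\infty$. Let $C$ be a completed algebraic closure of $k$, and take $\bar F\subset C$. Let $\mathbb F$ be the field with $q_\infty^{d!}$ elements, and put $F'=F\mathbb F$.

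Fix $\ell\ne p$ and an identification $\bar{\mathbb Q}_\ell=\mathbb C$. Let $\mathfrak o$ be the ring of integers of a sufficiently large finite extension of $\mathbb Q_\ell$, and put $\mathfrak o_m=\mathfrak o/\ell^m$. We write $G_n=GL_n(k)$ and $\nu=|\det|$. The symbol $\times$ denotes normalized parabolic induction, and $(\cdot)_{h\Gamma}$ denotes derived coinvariants.

Consider a representation of the Galois group of a finite extension of $k$ with residue field $\mathbb F_{q_1}$. Its *local weights* are the numbers $w$ such that a geometric Frobenius lift has an eigenvalue of absolute value $q_1^{w/2}$.

**Fact 1.1.1** ([De] 1.8.4). *Let $W$ be a Galois representation of a finite extension of $F$, pure of weight $w$. Each Jordan block of size $t$ of the monodromy operator at $\infty$ contributes the local weights $w-t+1,w-t+3,\dots,w+t-1$.*

We say that $W$ is *of type $t$* if all its blocks have size $t$. The number of blocks of each size is determined linearly by the multiplicities of the local weights. Hence a quotient of a representation of type $t$ is of type $t$.

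### 1.2. The Satake compactification

Fix a nonzero proper ideal $\mathfrak n\subset A$. The moduli space $M=M_{\mathfrak n}$ of Drinfeld modules of rank $d$ and level $\mathfrak n$ is smooth and affine of dimension $d-1$ over $F$. Let $j:M\to\overline M$ be its Satake compactification ([Pi2]), which is normal and projective. The maps defined by the action of $GL_d(\mathbb A^\infty)$ extend to finite maps of compactifications. These are compatible with a natural ample line bundle, whose Chern class we denote by $\eta$.

A *lattice* is a finitely generated projective $A$-module $\Lambda$. We put
$$V=\Lambda\otimes_Ak,\qquad \Gamma_\Lambda=\ker\big(GL(\Lambda)\to GL(\Lambda/\mathfrak n\Lambda)\big).$$
Let $\Omega_\Lambda$ be Drinfeld's space of injective $k$-linear maps $\omega:V\to C$, up to scalars. The group $\Gamma_\Lambda$ acts freely on it. The geometric components of $M$ are varieties $M_\Lambda$ with $M_\Lambda^{an}=\Gamma_\Lambda\backslash\Omega_\Lambda$ ([Dr1]). This uniformization is defined over a finite extension of $k$.

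Let $\Lambda'$ be a nonzero proper direct summand of $\Lambda$. Put $\Lambda''=\Lambda/\Lambda'$, and define $V',V'',\Gamma',\Gamma'',\Omega'$ accordingly. Let $P\subset GL(V)$ be the stabilizer of $V'$, with unipotent radical $N=\mathrm{Hom}(V'',V')$. Then $\Gamma_P=\Gamma_\Lambda\cap P$ is an extension of $\Gamma'\times\Gamma''$ by a discrete cocompact $A$-submodule $\Gamma_N\subset N$. Restriction to $V'$ gives a map
$$f:\Gamma_P\backslash\Omega_\Lambda\longrightarrow M_{\Lambda'}^{an}.$$
On its source we have the continuous function
$$h(\omega)=\min_{\lambda\in\Lambda\smallsetminus\Lambda'}\mathrm{dist}\big(\omega(\lambda),\omega(V')\big)\Big/\min_{\lambda\in\Lambda'\smallsetminus 0}|\omega(\lambda)|.$$

The following description is due to Kapranov ([Ka]) for $A=\mathbb F_q[T]$ and to Häberli ([Hä]) in general.

**Theorem 1.2.1.**

(i) *We have $\overline M_\Lambda(C)=\Gamma_\Lambda\backslash\coprod\Omega_{\Lambda'}$, the union being over the nonzero direct summands of $\Lambda$. The inclusion of $\Lambda'$ induces a finite map $\bar\iota:\overline M_{\Lambda'}\to\overline M_\Lambda$. Its restriction $\iota$ to $M_{\Lambda'}$ is a bijection onto a locally closed stratum.*

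(ii) *Let $B\subset M^{an}_{\Lambda'}$ be an open affinoid. For $t$ large, $f^{-1}(B)\cap\{h>t\}$ maps isomorphically onto $U\cap M_\Lambda^{an}$, where $U\subset\overline M_\Lambda^{an}$ is an open set that meets the stratum in $\iota(B)$. When $B$ shrinks to a classical point $x$ and $t\to\infty$, these sets $U$ form a fundamental system of neighbourhoods of $\iota(x)$.*

By normality and Riemann's extension theorem, $f$ extends to a retraction $U\to B$. The map $\bar\iota$ is defined over $\bar F$. Indeed, it commutes with the finite maps to weighted projective space given by the coefficients of $\phi_a$, for a nonconstant $a\in A$.

## 2. Coefficient systems

### 2.1. Level structures at infinity

Let $\phi$ be a Drinfeld module of rank $d$ over a perfect $\mathbb F$-algebra $R$, and let $\mathbf M=R\{\tau\}$ be its motive. The completion $R((\tau^{-1}))$ of $\mathbf M$ at $\infty$ is an isocrystal of rank $d$ over $k\hat\otimes R$. It is pure, since $\varpi\tau^{d\deg\infty}$ is bijective on $R[[\tau^{-1}]]$. The trivializations of its dual form a pro-étale torsor under $D^\times=D_d^\times$. This is Drinfeld's covering of $M_{F'}$. Isogenies induce isomorphisms of isocrystals, so the covering is equivariant for $GL_d(\mathbb A^\infty)$.

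We write $\mathcal F_\rho$ for the sheaf associated with a smooth representation $\rho$, and $\mathcal L_\rho$ for its dual. As $M$ is normal, the torsor reduces to $\mathcal O_D^\times$. So, for $\rho$ of finite rank, $\mathcal F_\rho$ has finite monodromy. Up to isomorphism, this sheaf does not change when $\rho$ is twisted by an unramified character.

### 2.2. Uniformization of the covering

For a perfectoid space $S$ over $\mathbb F$, let $X_S=(S\times_{\mathbb F_q}\mathrm{Spa}\,k)/\sigma$ be the Fargues–Fontaine curve, where $\sigma$ is the $q$-Frobenius of $S$ ([FS] II). Put $\mathcal E_n=\mathcal O(-1/n)$; its automorphism group is $D_n^\times$.

An $S$-point $\omega$ of $\mathbb P(V^\vee)$ gives a divisor $\zeta\subset X_S$ and, locally on $S$, a bundle
$$\mathcal E_\omega=\ker(\omega:V\otimes\mathcal O\to\mathcal O_\zeta)$$
of degree $-1$. At a geometric point, it is isomorphic to $\mathcal E_d$ if and only if it has no sections, that is, if and only if $\omega$ is injective on $V$. The trivializations of $\mathcal E_\omega$ therefore form a $GL(V)$-equivariant $D_d^\times$-torsor on $\Omega_\Lambda$. Its total space is the common limit of the Drinfeld and Lubin–Tate towers ([FGL], [SW]).

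**Lemma 2.2.1.** *This torsor is isomorphic to the inverse image of the covering of 2.1, compatibly with isogenies.*

*Proof.* Let $S=\mathrm{Spa}(R,R^+)$, and let $\phi$ be the Drinfeld module with period lattice $\omega(\Lambda)$. For $x\in\mathbf M$ and $\lambda\in\Lambda$, consider the map
$$k/A\to R,\qquad a\mapsto x\big(\exp_\phi(a\,\omega(\lambda))\big).$$
By residue duality it defines an element $\langle x,\lambda\rangle\in\Omega^1_A\hat\otimes R$. This pairing is bilinear over $A$ and transforms $\tau$ into $\sigma$. It is perfect over $A\hat\otimes R$ on geometric fibres, by Anderson's theorem ([An]; see [HJ] for general $A$). Hence it is perfect. Since $\tau$ is invertible away from $\zeta$, it extends to a perfect pairing on $|\varpi|>|\zeta|$.

The map above is $x'(0)\omega(\lambda)a+O(a^q)$. So on $|\varpi|>|\zeta|^q$ the form $\langle x,\lambda\rangle$ has at most a simple pole, along $\zeta$, with residue $\pm x'(0)\omega(\lambda)$. On this region the pairing is perfect on $\tau\mathbf M$. After trivializing $\Omega^1$ by $d\varpi$, we get $\mathbf M^\vee=\ker\omega$ there. Thus the bundle on $X_S$ defined by $(\mathbf M^\vee,\tau)$ near $\varpi=0$ is $\mathcal E_\omega$.

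It remains to see that a formal trivialization converges near $\varpi=0$. It is given by invariants $\sum x_n\varpi^n$ of $\varpi\tau^{d\deg\infty}$. These satisfy
$$|x_n|^{q_\infty^d}\le\max_i|U_i|\,|x_{n-i}|$$
for a convergent matrix $\sum U_i\varpi^i$, so the $|x_n|$ grow at most exponentially. We obtain a map of torsors, which is necessarily an isomorphism. □

### 2.3. Cohomology of the local tower, after Boyer

Fix a supercuspidal representation $\pi_0$ of $G_g$ with central character of finite order. Consider the segment $\pi_0\nu^{(1-s)/2},\dots,\pi_0\nu^{(s-1)/2}$. A virtual representation with this cuspidal support is determined by the orderings of the segment that occur in its normalized Jacquet module ([Ze] §2).

For $0\le i<s$, let $\pi_{s,i}$ be the irreducible representation whose orderings are those with the following two properties: the first term has exactly $i$ terms of the segment above it, and every initial part is an interval. Put $\pi_{s,i}=0$ for other $i$. Then $\pi_{s,0}=St_s$ and $\pi_{s,s-1}=Z_s$.

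Comparing orderings gives two identities, in which we suppress the unramified twists of the individual factors. First, cut the segment into a lower part of length $a$ and an upper part of length $b$. Then
$$[St_a\times Z_b]=[\pi_{s,b}]+[\pi_{s,b-1}].\tag{1}$$
Second, let $N$ be as in 1.2, with $\dim V''=e$. The Jacquet module $(\pi_{s,i})_N$ is zero unless $e=rg$ for an integer $r$, and in that case
$$[(\pi_{s,i})_N]=\sum_{a+b=r}[\pi_{s-r,i-b}\otimes(St_a\times Z_b)].\tag{2}$$
Here $a$ and $b$ count the terms below and above the initial interval.

Let $\rho$ be a bounded complex of smooth $\mathfrak o[D_d^\times]$-modules whose cohomology is finitely generated over $\mathfrak o$. We put
$$\Phi(\rho)=\varinjlim_U\ R\varprojlim_m R\Gamma_c(\Omega_{\Lambda,C},\mathcal F_{\rho\otimes^L\mathfrak o_m})^U,$$
where $U$ runs over the open pro-$p$ subgroups of $G_d$. By the finiteness theorems for the two towers ([Da] §3, [FS] IX.3), its cohomology groups are admissible $\mathfrak o[G_d]$-modules of bounded depth. Its reduction modulo $\ell^m$ is $R\Gamma_c(\Omega_{\Lambda,C},\mathcal F_{\rho\otimes^L\mathfrak o_m})$. An unramified twist of $\rho$ only twists the action of $G_d$.

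Let $\rho_s$ be the Jacquet–Langlands transfer of $St_s$, with a chosen invariant $\mathfrak o$-lattice. We write $\mathcal F_s$ and $\mathcal L_s$ for the corresponding sheaves.

**Theorem 2.3.1** ([Bo]; see [Da] §4.1). *Let $d=sg$. For all $i$,*
$$H^{d-1+i}\Phi(\rho_s)\otimes\bar{\mathbb Q}_\ell\simeq\pi_{s,i}\otimes W_i,$$
*where $W_i$ has dimension $g$ and the single local weight $d-s+2i$.*

## 3. Homology of congruence subgroups

This part is purely automorphic. Its arguments are close to those of Harder ([Ha2]) for trivial coefficients, and of [Fr] and [GHM] over number fields.

Let $\Lambda$ be a lattice of rank $n$. Put $\Gamma=\Gamma_\Lambda$, $G=GL(V)\simeq G_n$ and $\bar G=G/\varpi^{\mathbb Z}$.

### 3.1. Reduction theory and finiteness

A flag $Q$ of nonzero proper direct summands of $\Lambda$ defines a parabolic subgroup, with unipotent radical $N$ and Levi quotient $L$. Let $J(Q)\subset\{1,\dots,n-1\}$ be the set of ranks of its members. Let $\Gamma_L\subset L$ be the product of the congruence subgroups of its graded pieces. Flags are always taken modulo $\Gamma$, so there are finitely many of them. We put
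$$X_Q=\Gamma_LN\backslash\bar G,\qquad X=X_\emptyset.$$

A point $x\in X_Q$ gives an $\mathcal O_k$-lattice $x\mathcal O_k^n\subset V$ up to homothety. It therefore extends the graded pieces of $Q$ to vector bundles on the curve, up to a common twist. List their Harder–Narasimhan slopes $\mu_1,\dots,\mu_n$, piece after piece and in decreasing order within each piece. Set $\gamma_j=\mu_j-\mu_{j+1}$.

For $j\in J(Q)$, let $z_j=\mathrm{diag}(\varpi^{-1}I_j,I_{n-j})\in L$. Left translation by $z_j$ adds $\deg\infty$ to $\gamma_j$ and preserves the other $\gamma_i$. Reduction theory ([Ha1]) gives two facts.

- (R1) Right translation by a fixed element changes the $\gamma_j$ by a bounded amount. A subset of $X_Q$ on which all the $\gamma_j$ are bounded is relatively compact.
- (R2) Let $U$ be a compact open subgroup of $GL_n(\mathcal O_k)$. For $t$ large, the subset $\{\gamma_j>t\text{ for all }j\in J\}$ of $X/U$ is identified with the same subset of $\coprod_{J(Q)=J}X_Q/U$. This identification commutes with any given Hecke operator once $t$ is large.

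The following lemma is a variant at $\infty$ of the finiteness theorems of [Xu].

**Lemma 3.1.1.** *Let $R=\mathfrak o$ or $\mathbb C$, and let $\pi$ be an admissible $R[G]$-module of bounded depth. Then each $H_i(\Gamma,\pi)$ is finitely generated over $R$. For $R=\mathbb C$ almost all these groups vanish, and the Euler characteristic $\chi(\Gamma,\pi_1\nu^{t_1}\times\pi_2\nu^{t_2})$ does not depend on $t_1,t_2$.*

*Proof.* Let $U$ be a principal congruence subgroup of $GL_n(\mathcal O_k)$, and let $J(Q)=\{j\}$. The functions $1_{Nz_j^iU}$, for $i\ge0$, lie in a module parabolically induced from a finitely generated one. Such a module is noetherian ([DHKM], corollaries 1.4 and 1.5). So there are an integer $r$ and Hecke operators $h_i$ such that
$$1_{Nz_j^rU}=\sum_{i<r}1_{Nz_j^iU}*h_i.$$

Translate this relation on the left by the parabolic subgroup and on the right by $GL_n(\mathcal O_k)$. Then push it forward to $\Gamma_LN\backslash G$; the multiplicities that appear are powers of $p$. This expresses the characteristic function of any coset $xU$ in terms of those of $z_j^{-1}xU,\dots,z_j^{-r}xU$, using a finite set of operators independent of $x$. If $\gamma_j(x)$ is large, the relation also holds on $\Gamma\backslash G$, by (R2).

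So the $U$-invariants of $C_c^\infty(\Gamma\backslash G,R)$ are generated by the cosets on which all the $\gamma_j$ are below a fixed bound. These are finite in number modulo $\varpi^{\mathbb Z}$. Each bounded depth summand of $C_c^\infty(\Gamma\backslash G,R)$ therefore has a resolution by finitely generated projective modules, which can be taken finite if $R=\mathbb C$.

Now $H_*(\Gamma,\pi)=\mathrm{Tor}^G_*(C_c^\infty(\Gamma\backslash G,R),\pi)$. This is computed by a complex whose terms are images of idempotents in finite powers of $\pi^U$, for suitable $U$. In a family of induced representations these idempotents vary continuously, so their ranks are constant. □

### 3.2. Square integrable functions

Let $\mathcal A(X_Q)$ be the space of complex functions on $X_Q$ that are right invariant under some open subgroup. All Ext groups are taken among smooth representations that are trivial on $\varpi$. By Frobenius reciprocity,
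$$\mathrm{Ext}^i(\pi,\mathcal A(X_Q))=H_i(\Gamma_L,\pi_N)^*.$$

For $\kappa\in\mathbb R$, let $\mathcal A^\kappa\subset\mathcal A(X)$ be the space of $\varphi$ such that $q^{-\kappa\sum\gamma_j}\varphi$ is square integrable. It is stable under $G$ by (R1). Put $\theta_j=q_\infty^{j(n-j)/2+\kappa}$. An eigenfunction of $z_j$ with eigenvalue $\xi$ satisfies this integrability condition in the direction $\gamma_j\to+\infty$ exactly when $|\xi|<\theta_j$.

**Proposition 3.2.1.** *Let $\pi$ be a representation of $\bar G$ of finite length. Suppose that no eigenvalue of any $z_j$ on any $\pi_N$ has absolute value $\theta_j$.*

(i) *The space $\mathrm{Ext}^*(\pi,\mathcal A^\kappa)$ is finite dimensional, with Euler characteristic*
$$\sum_Q(-1)^{|J(Q)|}\chi(\Gamma_L,\pi_N^{>}).$$
*Here $\pi_N^>$ is the summand of $\pi_N$ on which $|z_j|>\theta_j$ for all $j\in J(Q)$.*

(ii) *If all the eigenvalues satisfy $|z_j|<\theta_j$, then $\mathrm{Ext}^*(\pi,\mathcal A^\kappa)\to\mathrm{Ext}^*(\pi,\mathcal A(X))$ is an isomorphism.*

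*Proof.* Let $\mathcal B_Q\subset\mathcal A(X_Q)$ consist of the functions on whose support the $\gamma_i$ with $i\notin J(Q)$ are bounded. Let $\mathcal G_Q$ be the space of their germs as all the $\gamma_j$, $j\in J(Q)$, tend to $+\infty$. Let $\mathcal G^\kappa_Q\subset\mathcal G_Q$ be the subspace defined by the weighted integrability condition.

For each set $J$, consider the functions on $X$ on whose support the $\gamma_i$ with $i\notin J$ are bounded. Adding up these subspaces in order of increasing $|J|$ filters $\mathcal A(X)$ and $\mathcal A^\kappa$. By (R2), the associated graded modules are $\bigoplus_Q\mathcal G_Q$ and $\bigoplus_Q\mathcal G_Q^\kappa$. In the same way, $\mathcal A(X_{Q_0})$ has a filtration with one piece for each flag $Q$ refining $Q_0$. That piece is the space of germs of $\mathcal B_Q$ in the directions $J(Q)\smallsetminus J(Q_0)$.

Each of these pieces is parabolically induced from the analogous space on $\Gamma_L\backslash L$. So we have to compute groups $\mathrm{Ext}_L(\pi_N,\cdot)$. For a fixed level and a fixed bound on the $\gamma_i$, the functions live on finitely many free orbits of $\prod z_j^{\mathbb Z}$.

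In one variable, $z_j-\xi$ is surjective with one-dimensional kernel on the sequences indexed by $\mathbb Z$ or by a half-line. The same holds on weighted square summable sequences on a half-line if $|\xi|<\theta_j$. On the latter space it is bijective if $|\xi|>\theta_j$. These operators have continuous right inverses, so the Koszul complexes of the $z_j-\xi_j$ can be computed one variable at a time.

Let $\pi'$ be an irreducible representation of $L$ on which each $z_j$ acts by $\xi_j$. A map of $L$-modules that induces a quasi-isomorphism on these Koszul complexes induces an isomorphism on $\mathrm{Ext}^*_L(\pi',\cdot)$. Hence passing from $\mathcal B_Q$ to germs does not change $\mathrm{Ext}^*(\pi,\cdot)$. Moreover $\mathrm{Ext}^*(\pi,\mathcal G_Q^\kappa)$ is the part of $\mathrm{Ext}^*(\pi,\mathcal B_Q)$ on which $|z_j|<\theta_j$ for all $j\in J(Q)$. This proves (ii).

By lemma 3.1.1 and descending induction on $|J(Q)|$, the spaces $\mathrm{Ext}^*(\pi,\mathcal B_Q)$ are finite dimensional. Take a generalized eigenspace of the $z_j$ in one of them, and let $J^>$ be the set of $j$ with $|z_j|>\theta_j$. It is counted $\sum_{I\subset J^>}(-1)^{|I|}$ times in the sum in (i). This number is $1$ if $J^>$ is empty and $0$ otherwise, which proves (i). □

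**Corollary 3.2.2.** *Suppose that $n=sg$ and that $Z_s$ is trivial on $\varpi$. Then*
$$H_i(\Gamma,Z_s)^*=\mathrm{Ext}^i(Z_s,L^2_{disc}(X)).$$

*Proof.* Take $\kappa=0$. In the Jacquet modules of $Z_s$ the lower terms of the segment come first, so (ii) applies. It remains to discard the orthogonal complement $\mathcal H$ of $L^2_{disc}(X)$.

Choose a finite resolution of $Z_s$ by finitely generated projective modules. It computes $\mathrm{Ext}^*(Z_s,\mathcal H)$ by a complex of Hilbert spaces with bounded differentials. The cohomology is finite dimensional, so it equals the space of harmonic vectors. This space is a finite dimensional normal module over the commutant of $G$ in $\mathcal H$. The commutant has no minimal projection, so the module is zero. □

### 3.3. Euler characteristics of induced representations

For functions $\varphi,\psi$ on the set of isomorphism classes of lattices, put
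$$(\varphi*\psi)(\Lambda)=\sum_{\Lambda'}\varphi(\Lambda')\,\psi(\Lambda/\Lambda'),$$
where $\Lambda'$ runs over the $\Gamma_\Lambda$-orbits of direct summands. This product is associative.

It is also commutative. If $\Lambda=\Lambda'\oplus\Lambda''$, then $GL(\Lambda)$ is transitive on the summands isomorphic to $\Lambda'$, and on those isomorphic to $\Lambda''$. The two stabilizers have images of the same order modulo $\mathfrak n$.

For a representation $\pi$ of $G_n$ of finite length, let $\chi(\pi)$ be the function $\Lambda\mapsto\chi(\Gamma_\Lambda,\pi)$, supported in rank $n$. It is invariant under unramified twists of $\pi$.

**Proposition 3.3.1.** *We have $\chi(\pi_1\times\pi_2)=\chi(\pi_1)*\chi(\pi_2)$.*

*Proof.* We may take $\pi_i$ irreducible on $G_{n_i}$ and trivial on $\varpi$. We argue by induction on $n=n_1+n_2$. By lemma 3.1.1, we may replace $\pi_1\times\pi_2$ by
$$\pi=\pi_1\nu^{n_2t}\times\pi_2\nu^{-n_1t},\qquad t\gg0.$$
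The eigenvalues of the $z_j$ on the Jacquet modules of $\pi$ are constant or exponential in $t$. So we can fix $\kappa$ such that proposition 3.2.1 applies for all large $t$.

The cuspidal support of $\pi$ tends to infinity in a fixed Bernstein component. Hence some element $b$ of the Bernstein centre has $b(\pi)$ unbounded. At a fixed level, $b$ is a bounded operator on the Hilbert space $(\mathcal A^\kappa)^U$. For suitable large $t$, the operator $b-b(\pi)$ is therefore both invertible and zero on $\mathrm{Ext}^*(\pi,\mathcal A^\kappa)$. So the sum in proposition 3.2.1 (i) vanishes.

Expand this sum by the geometric lemma of Bernstein and Zelevinsky. A term consists of three data:

- a constituent $\alpha_1\otimes\dots\otimes\alpha_a$ of a Jacquet module of $\pi_1$;
- a constituent $\beta_1\otimes\dots\otimes\beta_{a'}$ of a Jacquet module of $\pi_2$;
- a path from $(0,0)$ to $(a,a')$ with horizontal, vertical and diagonal steps.

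The three kinds of step give blocks $\alpha_i$, $\beta_j$ and $\alpha_i\times\beta_j$. The sign is $(-1)^v$, where $v$ is the number of interior vertices. These vertices must all lie in the set $\mathcal S$ defined by the condition $|z_j|>\theta_j$.

At a vertex, let $x$ and $y$ be the total ranks of the $\alpha$'s and $\beta$'s already used. As $t$ is large, the vertex is in $\mathcal S$ if $x/n_1>y/n_2$, and it is not if $x/n_1<y/n_2$.

The terms with $a=a'=1$ add up to $\chi(\pi)-\chi(\pi_1)*\chi(\pi_2)$. In all other cases, induction and commutativity show that all paths give the same function up to sign. It is enough to see that the signs cancel.

Replace each diagonal step by a horizontal step followed by a vertical one. The new corner lies in $\mathcal S$. Conversely, take an allowed path without diagonal steps. Any subset of its horizontal-vertical corners can be replaced by diagonals. The path begins horizontally and ends vertically, so it has at least one such corner. The sum of the signs over these subsets is therefore zero. □

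We put $\mathsf m_r=\chi(St_r)$ and $\mathsf c_r=\chi(Z_r)$, with $\mathsf m_0=\mathsf c_0=1$, and $\mathsf c(z)=\sum\mathsf c_rz^r$. By (1) and the proposition,
$$\mathsf m_a*\mathsf c_b=\chi(\pi_{a+b,b})+\chi(\pi_{a+b,b-1})\quad(a+b\ge1),\qquad \sum_a(-z)^a\mathsf m_a=\mathsf c(z)^{-1}.\tag{3}$$

## 4. Restriction of the direct images to the strata

### 4.1. Statement

A mixed complex on a variety over $\bar F$ will mean one that is defined over a finite extension of $F$ and spreads out to a mixed complex on a model over a finite field. The results of [BBD] apply to such complexes by spreading out. Let $u$ be the class of $\bar{\mathbb Q}_\ell(-1/2)$.

Let $\mathcal K(Y)$ be the Grothendieck group of mixed complexes on $Y$, modulo the relations
$$[\mathcal G\otimes W]=(\dim W)\,u^w[\mathcal G]$$
for the Galois representations $W$ that are pure of weight $w$ and of type $1$. Direct images and extension by zero act on these groups. On $\mathcal K(\mathrm{pt})$, the multiplicity of each pair (weight, local weight) is well defined. We put
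$$\epsilon=(-u)^{g-1}.$$

**Theorem 4.1.1.** *Let $\Lambda$ have rank $d=sg$, and let $\Lambda'$ be a direct summand of rank $d'=d-e$, with $0<e<d$. The class of $\iota^*Rj_*\mathcal L_s$ in $\mathcal K(M_{\Lambda'})$ is zero if $g\nmid e$. If $e=rg$, it is*
$$\epsilon^r\sum_{a+b=r}(-u^2)^a\,(\mathsf m_a*\mathsf c_b)(\Lambda/\Lambda')\,[\mathcal L_{s-r}].$$

The proof is given in 4.3.

### 4.2. Torsion coefficients

In this section $\mathcal F$ and $\mathcal L$ are the reductions of $\mathcal F_s$ and $\mathcal L_s$ modulo $\ell^m$. We use the étale cohomology of diamonds ([Sch]) and the comparison theorems [Hu] 3.8.1 and 5.7.2. The map $f$ of 1.2 factors as
$$\Gamma_P\backslash\Omega_\Lambda\xrightarrow{\ \alpha\ }\mathcal Y=N\Gamma_P\backslash\Omega_\Lambda\xrightarrow{\ \beta\ }M_{\Lambda'}^{an}.$$
By lemma 2.2.1, $\mathcal F$ and $\mathcal L$ descend to $\mathcal Y$. The retractions of 1.2 give Galois equivariant maps
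$$R^a\beta_*\mathcal L\longrightarrow R^af_*\mathcal L\longrightarrow\iota^*R^aj_*\mathcal L.\tag{4}$$

Let $Y$ be the v-sheaf over $\mathbb F$ that classifies the extensions
$$0\to\mathcal E_{d'}\to\mathcal E\to V''\otimes\mathcal O\to0$$
with $\mathcal E$ semistable. It is open in $H^1(\mathcal E_{d'})^e$. So $Y\to\mathrm{Spd}\,\mathbb F$ is representable in locally spatial diamonds, partially proper and cohomologically smooth ([FS] II.2.5). The group $D_{d'}^\times\times GL(V'')$ acts on $Y$. The trivializations of $\mathcal E$ form a $D_d^\times$-torsor $\widetilde Y\to Y$, which defines an equivariant sheaf $\mathcal F$.

**Lemma 4.2.1.** *The map $N\backslash\Omega_\Lambda\to\Omega'$, with its sheaf $\mathcal F$, is the twist of $(Y,\mathcal F)$ by the $D_{d'}^\times$-torsor on $\Omega'$.*

*Proof.* Split $V=V'\oplus V''$. An extension $\omega$ of a point $\omega'$ of $\Omega'$ is a linear map $V''\to H^0(\mathcal O_\zeta)$, and $N$ acts by translations. We have an exact sequence of v-sheaves
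$$0\to V'\to H^0(\mathcal O_\zeta)\to H^1(\mathcal E_{\omega'})\to0.$$
So the quotient by $N$ is $\mathrm{Ext}^1(V''\otimes\mathcal O,\mathcal E_{\omega'})$, and $\omega$ maps to the class of $\mathcal E_\omega$. This bundle is semistable exactly when $\omega\in\Omega_\Lambda$. □

Let $E_m$ be the compactly supported cohomology of $(\Gamma''\backslash Y,\mathcal F)$ relative to $\mathrm{Spd}\,\mathbb F$. It is the $\Gamma''$-homology of a geometric constant term in the sense of [HHS]. Its cohomology carries commuting smooth actions of $D_{d'}^\times$, of $\mathrm{Gal}(\bar{\mathbb F}/\mathbb F)$ and of the centre of $GL(V'')$.

Base change and Poincaré duality give
$$R\beta_!\mathcal F=\mathcal F_{E_m},\qquad R\beta_*\mathcal L=R\mathcal Hom(\mathcal F_{E_m},\mathfrak o_m)(-e)[-2e].\tag{5}$$
Indeed, $\beta$ is the quotient of a smooth map of dimension $e$ by a free action of a locally pro-$p$ group. So a Haar measure on $N$ identifies its dualizing complex with $\mathfrak o_m(e)[2e]$ ([Sch] §24).

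**Lemma 4.2.2.** *The centre of $GL(V'')$ acts on $H^*(E_m)$ with finite orbits.*

*Proof.* A point of $\widetilde Y$ is a pair of maps $\mathcal E_{d'}\to\mathcal E_d\to V''\otimes\mathcal O$. The Frobenius relative to $\mathbb F$ acts on the sections of $\mathcal O(\lambda)$, for $d!\lambda\in\mathbb Z$, as multiplication by $\varpi^{d!\lambda}$. It therefore acts on $\widetilde Y$ as the central element
$$(\varpi^{d!/d'-d!/d},\ \varpi^{d!/d'})\in D_d^\times\times GL(V'').$$
So $\varpi^{d!/d'}\in GL(V'')$ acts on $H^*(E_m)$, up to a unit of $\mathfrak o_m$, as a generator of $\mathrm{Gal}(\bar{\mathbb F}/\mathbb F)$. Both this Galois group and $\mathcal O_k^\times$ are profinite and act smoothly. □

This relation between Frobenius and a central element is analogous to the one used in [LR] and [Pi1] for Shimura varieties.

**Proposition 4.2.3.** *The module $H^*(E_m)$ is finite, and the composite maps (4) are isomorphisms.*

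*Proof.* Let $x$ be a classical point of $M^{an}_{\Lambda',C}$. Let $B$ run over small polydiscs around $x$, and put $\mathcal Y_B=\beta^{-1}(B)$. By theorem 1.2.1, the stalk of $R^*j_*\mathcal L$ at $\iota(x)$ is
$$H^+=\varinjlim_{B,t}H^*(\mathcal Y_B\cap\{h>t\},\alpha_*\mathcal L).$$
It is finite, because it is the stalk of an algebraic constructible complex. Fix a nonconstant $a\in A$, and let $T$ be the scalar $a\in GL(V'')$. It acts on $\mathcal Y_B$ and multiplies $h$ by $|a|^{\pm1}$.

*First step: one can replace $\alpha_*\mathcal L$ by $\mathcal L$.* Let $\Psi$ be the group of characters of the pro-$p$ group $N/\Gamma_N$. It is a finitely generated projective $A$-module. On $N\backslash\Omega_\Lambda$ we have
$$\alpha_*\mathcal L=\bigoplus_{\psi\in\Psi}\mathcal L\otimes\mathcal N_\psi,$$
where $\mathcal N_\psi$ is the local system of rank one defined by $\psi$. Each $\Gamma''$-stable subset $\Sigma\subset\Psi$ thus defines a direct summand $H^+(\Sigma)$ of $H^+$. The element $T$ gives an isomorphism $H^+(\Sigma)\simeq H^+(a\Sigma)$.

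For $\psi\ne0$, let $v(\psi)$ be the largest integer $v$ such that $\psi\in a^v\Psi$. Sorting the characters by $v(\psi)$ modulo $n$ decomposes $H^+(\Psi\smallsetminus0)$ into $n$ isomorphic summands. This holds for every $n$, and the module is finite, so it is zero.

*Second step: removing the condition $h>t$.* Put
$$H=\varinjlim_BH^*(\mathcal Y_B,\mathcal L),\qquad H^-=\varinjlim_{B,t}H^*_{\{h\le t\}}(\mathcal Y_B,\mathcal L).$$
Then $H$ is the stalk of $R^*\beta_*\mathcal L$ at $x$, and we have a $T$-equivariant long exact sequence
$$\cdots\to H^-\to H\to H^+\to\cdots.$$

For every $n\ge1$, the operator $T^n-1$ is invertible on $H^-$ (compare [FS] IV.5). To see this, push $\mathcal L$ forward to $\mathbb R$ by $\log h$, and take an equivariant flasque resolution. The limit over $t$ is computed by the sections whose support is bounded above. As $T$ translates $\mathbb R$, one of the two geometric series for $(T^n-1)^{-1}$ is a locally finite sum on such sections.

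It follows that the kernel and the cokernel of $T^n-1$ on $H$ have length at most $2\,\mathrm{length}(H^+)$.

Let $K$ be an open normal pro-$p$ subgroup of $D_{d'}^\times$. The complex $\mathcal F_{E_m^K}$ is a direct summand of $\mathcal F_{E_m}$, and it is constant near $x$. By (5), the dual of $H^*(E_m)^K$ is a $T$-stable direct summand of $H$. On it, $T$ acts by the contragredient action times a unit of $\mathfrak o_m$. So, for $n$ divisible by the order of $\mathfrak o_m^\times$, the kernel of $T^n-1$ on $H^*(E_m)^K$ has length bounded independently of $n$ and $K$.

By lemma 4.2.2 these kernels exhaust $H^*(E_m)$, which is therefore finite. Then $H$ is finite by (5), and so is $H^-$. Some power $T^n$ acts trivially on $H^-$, which forces $H^-=0$.

Thus (4) is bijective at all classical points. Its source is locally constant and its target is algebraically constructible, so it is an isomorphism. □

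### 4.3. Proof of theorem 4.1.1

We have $E_{m+1}\otimes^L\mathfrak o_m=E_m$. By proposition 4.2.3, $E=R\varprojlim E_m$ is a perfect complex of $\mathfrak o$-modules. An open normal pro-$p$ subgroup of $D_{d'}^\times$ that fixes $H^*(E_1)$ fixes all the $H^*(E_m)$, so $E$ is smooth. By (4) and (5), with $\bar{\mathbb Q}_\ell$-coefficients,
$$\iota^*R^aj_*\mathcal L_s\simeq\mathcal L_{H^{2e-a}(E)}(-e)\tag{6}$$
on $M_{\Lambda',C}^{an}$. This isomorphism is equivariant for an open subgroup of $\mathrm{Gal}(\bar k/k)$, which acts on $E$ through $\mathrm{Gal}(\bar{\mathbb F}/\mathbb F)$.

The comparison theorem for $H^0$ makes (6) algebraic over $C$. The mixed sheaf on the left thus has finite geometric monodromy. Over a finite extension of $F$, it is a sum of sheaves $\mathcal N\otimes W$, with $\mathcal N$ of finite monodromy and $W$ a mixed Galois representation. By (6), each $W$ has finite inertia at $\infty$. By fact 1.1.1, its weights are its local weights. The class we want is therefore determined by the class of $E$ as a representation of $D_{d'}^\times$ graded by local weight. We also record this grading by powers of $u$.

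We compute $[E]$ by applying $\Phi$ in rank $d'$. Up to an unramified twist of the action of $G_{d'}$, lemma 4.2.1 gives
$$R\Gamma_c(\Omega'_C,\mathcal F_{E_m})=R\Gamma_c(\Gamma''N\backslash\Omega_{\Lambda,C},\mathcal F)=\big(R\Gamma_c(\Omega_{\Lambda,C},\mathcal F)_N\big)_{h\Gamma''}.$$
Jacquet functors preserve admissibility over $\mathfrak o$ ([DHKM], corollary 1.5), and they preserve bounded depth. By lemma 3.1.1, the cohomology of $(\Phi(\rho_s)_N)_{h\Gamma''}$ is then finitely generated over $\mathfrak o$ at each level. So we can pass to the limit:
$$\Phi(E)\simeq(\Phi(\rho_s)_N)_{h\Gamma''}.\tag{7}$$

After inverting $\ell$, the map induced by $\Phi$ on graded Grothendieck groups is injective. Indeed, for irreducible $\rho'$, the only essentially square integrable constituent of $\Phi(\rho')$ is the transfer of $\rho'$.

Theorem 2.3.1 says that
$$[\Phi(\rho_s)]=g\sum_i(-1)^{d-1+i}u^{d-s+2i}[\pi_{s,i}].$$
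Insert (2) into (7), and use proposition 3.3.1. We get $[E]=0$ if $g\nmid e$. If $e=rg$, we get, up to unramified twists of $\rho_{s-r}$,
$$[E]=\sum_{a+b=r}(-1)^{e+b}u^{e-r+2b}\,(\mathsf m_a*\mathsf c_b)(\Lambda'')\,[\rho_{s-r}].$$
The duality in (6) replaces $u^{e-r+2b}$ by $u^{e-r+2a}$. Finally, $(-1)^{e+b}u^{e-r+2a}=\epsilon^r(-u^2)^a$. □

## 5. The intersection complex and its cohomology

### 5.1. The intersection complex

We normalize $IC_s=(j_{!*}(\mathcal L_s[d-1]))[1-d]$.

We use the following results of Morel ([Mo], section 4.1). Let ${}^wD^{\le a}$ and ${}^wD^{>a}$ be the categories of mixed complexes all of whose perverse cohomology sheaves have weights $\le a$, respectively $>a$. They form a t-structure, and its truncation functor $w_{\le a}$ is triangulated. Direct image with proper support by a quasi-finite map preserves ${}^wD^{\le a}$. For a perverse sheaf $\mathcal G$ that is pure of weight $a$, we have $j_{!*}\mathcal G=w_{\le a}Rj_*\mathcal G$.

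The functors $w_{\le a}$ respect the relations that define $\mathcal K$, so they act on it.

**Theorem 5.1.1.** *Let $\Lambda$ have rank $d=sg$. In $\mathcal K(\overline M_\Lambda)$ we have*
$$[IC_s]=\sum_{r,\Lambda'}\epsilon^r\,\mathsf c_r(\Lambda/\Lambda')\,[\iota_!\mathcal L_{s-r}],\tag{8}$$
$$[Rj_*\mathcal L_s]=\sum_{r,\Lambda'}(-u^2\epsilon)^r\,\mathsf m_r(\Lambda/\Lambda')\,[\bar\iota_*IC_{s-r}].\tag{9}$$
*Here $0\le r<s$, and $\Lambda'$ runs over the $\Gamma_\Lambda$-orbits of direct summands of corank $rg$. In (9), the terms of index $r$ form the part of perverse weight $d-1+r$.*

*Proof.* Let $e_s$ be the right-hand side of (8). Since $*$ is associative and commutative, theorem 4.1.1 can be written
$$[Rj_*\mathcal L_s]=e_s+\sum_{r\ge1,\,\Lambda'}(-u^2\epsilon)^r\,\mathsf m_r(\Lambda/\Lambda')\,\bar\iota_*e_{s-r}.$$

By induction on $s$, we have $e_{s-r}=[IC_{s-r}]$ for $r\geq 1$. The term of index $r$ then has perverse weight
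$$r(g+1)+(d-1-rg)=d-1+r.$$
So it is killed by $w_{\le d-1}$.

The term of index $r$ in $e_s$ is the extension by zero of a class of perverse weight
$$r(g-1)+(d-1-rg)=d-1-r.$$
So $e_s$ is fixed by $w_{\le d-1}$. Applying $w_{\le d-1}$ to the identity above gives (8), and (9) follows. □

**Corollary 5.1.2.** *On a stratum of codimension $e$, the cohomology sheaves of $IC_s$ vanish if $g\nmid e$, and they are pure of weight $e-e/g$ otherwise.*

*Proof.* Apply (9) to $\pi_0^\vee$ and dualize. Each constituent of the kernel of $j_!\mathcal L_s[d-1]\to IC_s[d-1]$ has weight $d-1-r$ for some $r\ge1$. After a finite extension, it is a summand of some $\bar\iota_*IC_{s-r}[d-1-rg]$ tensored with a Galois representation, which must have weight $r(g-1)$. By induction, its cohomology sheaves have the stated properties. We conclude because $j_!\mathcal L_s$ vanishes on the boundary. □

### 5.2. Cohomology of the open variety

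Modulo $\ell^m$, uniformization identifies $R\Gamma_c(M_{\Lambda,C},\mathcal F_s)$ with $\Phi(\rho_s)_{h\Gamma_\Lambda}$. By lemma 3.1.1, this also holds over $\mathfrak o$. The $W_i$ of theorem 2.3.1 have distinct local weights, so Poincaré duality gives
$$H^n(M_\Lambda,\mathcal L_s)=\bigoplus_iH_{n-d+1+i}(\Gamma_\Lambda,\pi_{s,i})^*\otimes W_i^\vee(1-d).\tag{10}$$
The summand of index $i$ has local weight $d+s-2-2i$. After summing over the components of $M$, this decomposition is compatible with change of level and with the Hecke action.

**Lemma 5.2.1.** *Suppose that $\rho_s$ is trivial on $\varpi$. The lowest possible local weight in $\varinjlim_{\mathfrak n}H^*(M_{\mathfrak n},\mathcal L_s)$ is $d-s$. As a graded $GL_d(\mathbb A^\infty)$-module, the part of that weight is*
$$\bigoplus_{\Pi\in\mathcal C(\rho_s)}(\Pi^\infty)^{\oplus g}[1-d]\ \oplus\bigoplus_{\Pi\in\mathcal R(\rho_s)}(\Pi^\infty)^{\oplus g}[s-d].$$

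*Proof.* This part is the summand $i=s-1$ of (10). By corollary 3.2.2, in degree $d-s+a$ it consists of $g$ copies of
$$\bigoplus_\Pi\Pi^\infty\otimes\mathrm{Ext}^a(Z_s,\Pi_\infty),$$
where $\Pi$ runs over the discrete spectrum of $GL_d(F)\varpi^{\mathbb Z}\backslash GL_d(\mathbb A)$. Only those $\Pi_\infty$ with the same cuspidal support as $Z_s$ contribute.

By [MW], $\Pi$ occurs once and is a Speh representation of some length $b$ built on a cuspidal representation $\Pi_0$. By [Lf], $\Pi_{0,\infty}$ is tempered, so its cuspidal support is a union of centred segments. The support of $\Pi_\infty$ is the union of $b$ consecutive translates of it. This is a single segment without repetition only if $b=1$ and $\Pi_\infty=St_s$, or $b=s$ and $\Pi_\infty=Z_s$.

Finally, $\mathrm{Ext}^*(Z_s,Z_s)$ and $\mathrm{Ext}^*(Z_s,St_s)$ are one-dimensional, in degrees $0$ and $s-1$ respectively ([Da] §2.1). □

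An unramified twist makes any $\rho_s$ trivial on $\varpi$. So in all cases the local weight $d-s$ occurs only in degrees $d-s$ and $d-1$.

### 5.3. Intersection cohomology

For a complex of Galois representations, let $\mathrm{ch}\in\mathbb Z[u^{\pm1}]$ be its Euler characteristic graded by local weight.

**Lemma 5.3.1.** *We have*
$$\mathrm{ch}\,IH^*(\overline M_\Lambda,\mathcal L_s)=g\,\epsilon^s\,\mathsf c_s(\Lambda)\,(1+u^2+\dots+u^{2s-2}).$$

*Proof.* Let $\mathsf h_s$ and $\mathsf i_s$ be the functions of $\Lambda$ given by $\epsilon^{-s}\,\mathrm{ch}\,H^*(M_\Lambda,\mathcal L_s)$ and $\epsilon^{-s}\,\mathrm{ch}\,IH^*(\overline M_\Lambda,\mathcal L_s)$. By (10),
$$\mathsf h_s=g\sum_i(-u^2)^{s-1-i}\chi(\pi_{s,i}).$$
By (3), it follows that
$$(1-u^2)\sum_{s\ge1}\mathsf h_sz^s=g\big(\mathsf c(z)\,\mathsf c(u^2z)^{-1}-1\big).$$
By (9) and (3), $\sum\mathsf h_sz^s=\mathsf c(u^2z)^{-1}\sum\mathsf i_sz^s$. Hence $(1-u^2)\sum\mathsf i_sz^s=g(\mathsf c(z)-\mathsf c(u^2z))$. □

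For a pure perverse sheaf $\mathcal G$ on $\overline M_\Lambda$ and $b\ge0$, put
$$\mathrm{Pr}^b(\mathcal G)=\ker\big(\eta:H^b(\mathcal G)\to H^{b+2}(\mathcal G)(1)\big).$$
By purity and the hard Lefschetz theorem ([BBD] 5.4.10), the local weights of $\mathrm{Pr}^b(\mathcal G)$ depend linearly on the class of $\mathcal G$ in $\mathcal K$. They do not depend on the choice of the ample class.

**Proposition 5.3.2.** *Let $\mathcal P_0=IC_s[d-1]$. Then $\mathrm{Pr}^0(\mathcal P_0)$ is of type $s$. If $s>1$, then $\mathrm{Pr}^{s-1}(\mathcal P_0)$ is of type $1$. The other $\mathrm{Pr}^b(\mathcal P_0)$ vanish.*

*Proof.* As $M_\Lambda$ is affine, $\mathcal P=Rj_*\mathcal L_s[d-1]$ is perverse, and $H^b(\mathcal P)=0$ for $b>0$. Put $\mathcal P_r=\mathrm{gr}^W_{d-1+r}\mathcal P$ and $I_r^b=H^b(\mathcal P_r)$. The class of $\mathcal P_r$ is given by (9). If $s=1$, then $\mathcal P=\mathcal P_0$, and the result follows from (10).

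Let $s>1$. By induction, for $1\le r<s$, the sheaf $\mathcal P_r$ satisfies the conclusion of the proposition with $s-r$ in place of $s$. For $r\ge s$ it is zero.

The weight spectral sequence of $\mathcal P$ degenerates at $E_2$, by purity. Its rows are complexes
$$\cdots\to I_2^{b-2}\xrightarrow{\ \partial\ }I_1^{b-1}\xrightarrow{\ \partial\ }I_0^b\to0,$$
and $\partial$ commutes with $\eta$. The vanishing of $H^{>0}(\mathcal P)$ shows that such a row is exact at $I_0^b$ for $b\ge1$, and at $I_1^{b-1}$ for $b\ge2$.

Let $b\ge1$, and write an element of $\mathrm{Pr}^b(\mathcal P_0)$ as $\partial x$. Then $\partial\eta x=0$, so $\eta x\in\partial I_2^b$. By hard Lefschetz, $I_2^b=\eta I_2^{b-2}$. Hence $\eta(x-\partial y)=0$ for some $y$. Thus $\mathrm{Pr}^b(\mathcal P_0)$ is a quotient of $\mathrm{Pr}^{b-1}(\mathcal P_1)$. This proves the assertions for $b\ge1$, with one exception: for $s\ge3$, we only know that $\mathrm{Pr}^1(\mathcal P_0)$ is of type $s-1$.

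For $r\ge1$, the local weights of $I_r^*$ are at least $d-s+2r$. Therefore
$$IH^*(\overline M_\Lambda,\mathcal L_s)\to H^*(M_\Lambda,\mathcal L_s)\ \text{ is bijective in local weights }\le d-s.\tag{11}$$
Suppose that $s\ge3$ and $\mathrm{Pr}^1(\mathcal P_0)\ne0$. Then $IH^{d-2}\simeq IH^d(1)$ contains the local weight $(d-2)-(s-2)=d-s$. By (11) and lemma 5.2.1, that weight occurs only in degrees $d-s$ and $d-1$. This is a contradiction.

The Lefschetz decomposition now has only two parts. The part attached to $\mathrm{Pr}^{s-1}(\mathcal P_0)$ contributes a multiple of $u^{d-s}(1+u^2+\dots+u^{2s-2})$ to $\mathrm{ch}$. By lemma 5.3.1, so does $\mathrm{Pr}^0(\mathcal P_0)$. As it is pure of weight $d-1$, it is of type $s$. □

*Proof of the theorem of the introduction.* Write $\rho=\rho_s$. Sum over the components of $M_{\mathfrak n}$ and pass to the limit over $\mathfrak n$. The class $\eta$ is Hecke invariant. So proposition 5.3.2 gives a decomposition, equivariant for the Hecke and Galois actions,
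$$IH^*=\mathrm{Pr}^0[1-d]\ \oplus\ \bigoplus_{i=0}^{s-1}IH^{d-s}(-i)[s-d-2i],$$
where the second summand is omitted if $s=1$.

For $s>1$, the space $IH^{d-s}$ has the single local weight $d-s$. By (11) and lemma 5.2.1, it is the sum of $g$ copies of each $\Pi^\infty$ with $\Pi\in\mathcal R(\rho)$.

As a Hecke module, $\mathrm{Pr}^0$ is the direct sum of its $s$ local weight spaces. Powers of the monodromy operator map each of them isomorphically onto the lowest one. By (11) and lemma 5.2.1, the lowest one is the sum of $g$ copies of each $\Pi^\infty$ with $\Pi\in\mathcal C(\rho)$. So $\mathrm{Pr}^0$ is the sum of $sg=d$ copies of each of these representations.

The $\Pi^\infty$ are pairwise non-isomorphic, by strong multiplicity one. We define the $\sigma_\Pi$ as the multiplicity spaces. Their weights are given by the purity of intersection cohomology, and their monodromy at $\infty$ by proposition 5.3.2. □
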